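\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand\Rm{\operatorname{Rm}}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\scal{\operatorname{scal}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\inj{\operatorname{inj}}
\newcommand\dist{\operatorname{dist}}
\newcommand\dv{\operatorname{div}}
\newcommand\bbR{\mathbb R}
\newcommand\bbE{\mathbb E}
\newcommand\cU{\mathcal U}
\newcommand\CI{\mathcal C^\infty}
\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}

\begin{document}

\title[Relatively isospectral sets in low dimensions]{Compactness and finiteness of relatively isospectral sets in dimensions two, three and four}
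\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that relatively isospectral sets of complete manifolds of dimension two or three are compact, whatever their geometry at infinity. In dimension four we show that such sets do not collapse and contain finitely many diffeomorphism types. In particular, only finitely many closed smooth four-manifolds carry a metric with a given spectrum. The four-dimensional results rest on a lower bound for the heat kernel that holds on every closed manifold.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The spectrum of the Laplacian does not determine a Riemannian manifold, but one expects it to leave only a compact set of possibilities. Osgood, Phillips and Sarnak \cite{OPS} proved this for closed surfaces by combining the heat invariants with the determinant of the Laplacian. In higher dimensions the results long required an extra hypothesis, such as a fixed conformal class \cite{BPY,CY}, a lower bound on the length of closed geodesics \cite{And}, or a curvature bound \cite{BPP,Zhou}. Recently Li, Wu and Zhou \cite{LWZ} removed these hypotheses for closed three-manifolds. In dimension four, the compactness theorems known to us make conformal or curvature assumptions \cite{CX,LW,Zhou}, and the theorems bounding the number of topological types make curvature assumptions \cite{BPP}.

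On non-compact manifolds the spectrum has to be replaced by scattering data. Hassell and Zelditch \cite{HZ} treated isophasal exterior domains in the plane, and Aldana \cite{Ald} treated conformal isoresonant surfaces with cusps. Borthwick and Perry \cite{BP} treated isoresonant surfaces that are hyperbolic near infinity, as well as isophasal three-manifolds of this kind with negative curvature. Albin, Aldana and Rochon \cite{AAR} then introduced relative isospectrality and proved compactness for surfaces whose ends are asymptotic to funnels or cusps. We use their notion, with no condition on the ends.

All manifolds below are connected, of dimension $n\ge2$, and complete as metric spaces. They may have a smooth boundary, on which we impose Dirichlet conditions (Neumann conditions work equally well). We write $H_t(x,y)$ for the kernel of $e^{-t\Delta}$, where $\Delta\geq0$.

\begin{definition}
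A family $(M_i,g_i)$ is \textbf{isospectral relative to $\cU_\infty$} if there are compact sets $K_i\subset M_i\setminus\pa M_i$ and isometries $M_i\setminus K_i\cong\cU_\infty$ such that the relative heat traces
\[
\theta_i(t)=\int_{K_i}H^i_t(x,x)\,dx-\int_{K_0}H^0_t(x,x)\,dx+\int_{\cU_\infty}\big(H^i_t-H^0_t\big)(x,x)\,dx
\]
with respect to a fixed member $(M_0,g_0)$ vanish for all $t>0$.
\end{definition}

The last integral always converges (see \S\ref{sec:red}), and $\theta_i(t)=\Tr(e^{-t\Delta_i}-e^{-t\Delta_0})$ whenever this difference is trace class. For $\cU_\infty=\emptyset$ we recover isospectral closed manifolds. Our proofs use only that
\begin{equation}\label{weak}\tag{$*$}
|\theta_i(t)|\le C_Nt^N\quad\text{for all $N$ and $0<t\le1$, with $C_N$ independent of $i$.}
\end{equation}

\begin{maintheorem}\label{thm:compact}
Let $(M_i,g_i)$ be a sequence of $n$-manifolds, isospectral relative to $\cU_\infty$. Assume that $n\le3$, or that $\int_{K_i}|\Rm|^p$ is bounded for some $p>n/2$. Then there are a Riemannian manifold $(M,g_\infty)$, a subsequence, and diffeomorphisms $\phi_k:M\to M_{i_k}$ such that $\phi_k^*g_{i_k}\to g_\infty$ in $\CI$. The maps $\phi_k\circ\phi_l^{-1}$ can be taken to be the identity on the part of $\cU_\infty$ outside any prescribed neighborhood of $K_0$.
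\end{maintheorem}

For surfaces this removes every assumption on the ends from the theorem of \cite{AAR}. For $n=3$ it extends \cite{LWZ} to the relative setting and removes the curvature assumptions of \cite{BP}. For general $n$ it weakens the pointwise curvature bound of \cite{Zhou} to an integral one. Some shrinking of $\cU_\infty$ is unavoidable, as one sees by taking all $M_i$ to be one flat torus and $\cU_\infty$ to be two discs placed closer and closer together. Unlike in \cite{HZ}, the boundary is not allowed to move.

Our main result concerns dimension four, where we make no additional hypothesis.

\begin{maintheorem}\label{thm:four}
Let $(M_i,g_i)$ be a family of four-manifolds, isospectral relative to $\cU_\infty$.
\begin{enumerate}
\item[(i)] There is $\kappa>0$ such that $\Vol B(x,r)\ge\kappa r^4$ for all $i$, all $x\in K_i$ and all $r\le1$.
\item[(ii)] The manifolds $M_i$ fall into finitely many diffeomorphism types.
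\item[(iii)] The conclusion of Theorem~\ref{thm:compact} holds for any sequence in the family along which $\sup_{x\in K_i}\int_{B(x,r)}|\Rm|^2\to0$ as $r\to0$, uniformly in $i$.
\end{enumerate}
\end{maintheorem}

Thus the closed four-manifolds with a given spectrum have bounded diameter, are precompact in the Gromov--Hausdorff topology, and have finitely many diffeomorphism types. We do not prove that they are compact in $\CI$. A singularity modelled on $\bbR^4/\Gamma$ contributes to the heat trace at the same order as $\int|\Rm|^2$, and we do not know how to exclude curvature concentrating in this way.

The proof of Theorem~\ref{thm:four} has two ingredients, neither of which involves isospectrality. The first is an inequality whose constant depends on no geometric bound.

\begin{maintheorem}\label{thm:log}
On every closed Riemannian $n$-manifold and for every $t>0$,
\[
\int_M\log\big((4\pi t)^{n/2}H_t(x,x)\big)\,dx\ \ge\ \frac t6\int_M\scal\ -\ C_n\,t^2\int_M|\Rm|^2 .
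\]
\end{maintheorem}

We prove it by an entropy computation in the spirit of \cite{Ni}, carried out along the development of a Euclidean Brownian bridge. Comparing it with the heat trace bounds the integral of $A-1-\log A$, where $A=(4\pi t)^{n/2}H_t(x,x)$, and in dimension four this rules out collapse. The second ingredient is a finiteness theorem.

\begin{maintheorem}\label{thm:finite}
Given $\Lambda,V,\kappa>0$, there are finitely many diffeomorphism types of closed Riemannian four-manifolds with
\[
\int_M|\Rm|^2\le\Lambda,\qquad\Vol M\le V,\qquad \Vol B(x,r)\ge\kappa r^4\quad(x\in M,\ r\le1).
\]
\end{maintheorem}

Anderson and Cheeger \cite{AC} proved this under a two-sided bound on the Ricci curvature. That bound was weakened to an integral one by Qian \cite{Qian} and to a lower one by Jiang and Wei \cite{JW}. Having no such bound, we smooth the metric by a local Ricci flow away from boundedly many points and then count the regions that are not conical. Earlier smoothing theorems for small $L^{n/2}$ curvature assume a Sobolev or entropy bound \cite{CCL,Mar,LL}, or that the total energy is small \cite{Str}. Neither is available here.

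\section{Reduction to closed manifolds}\label{sec:red}

We begin with a locality estimate of the kind used in \cite{Don,AAR}. What matters is that its constants see only a fixed collar.

\begin{lemma}\label{lem:local}
Let $A$ and $A'$ be manifolds sharing an open set $\mathcal V$. Let $\chi\in\CI(\mathcal V)$ have support closed in both, with $G=\operatorname{supp}d\chi$ compact and disjoint from the boundary. Suppose that $\chi=1$ on a measurable set $S$ disjoint from a neighborhood $\widetilde G$ of $G$. Then
\[
\int_S|H^A_t(x,x)-H^{A'}_t(x,x)|\,dx\le C_Nt^N,\qquad 0<t\le1,
\]
where $C_N$ depends only on $N$ and on the restrictions of $\chi$ and the metric to $\widetilde G$.
\end{lemma}

\begin{proof}
Let $f\in L^2(S)$. On either manifold, $e^{-t\Delta}f$, extended by zero to $t<0$, solves the heat equation on $\widetilde G\times\bbR$ and has $L^2$ norm at most $\|f\|_2$ at each time. Interior estimates bound each of its derivatives on $G\times[-1,1]$ by a multiple of $\|f\|_2$. Taylor's formula at $t=0$ and duality then give
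\[
\|H_t(z,\cdot)\|_{L^2(S)}+\|\nabla_zH_t(z,\cdot)\|_{L^2(S)}\le C_Nt^N,\qquad z\in G.
\]
For $x\in S$, Duhamel's principle gives
\[
H^{A'}_t(x,x)-H^{A}_t(x,x)=\int_0^t\!\!\int_GH^A_{t-s}(x,z)\,\big([\Delta,\chi]H^{A'}_s(\cdot,x)\big)(z)\,dz\,ds,
\]
and we conclude by the Cauchy--Schwarz inequality in $x$.
\end{proof}

The same argument works on any bounded time interval. If $\cU_\infty=\emptyset$, put $\widehat M_i=M_i$. Otherwise choose a smooth compact neighborhood $W_0\ne M_0$ of $K_0$ in the interior of $M_0$, as small as we please. Put $\Sigma=\pa W_0$ and $E=\overline{M_0\setminus W_0}$. Then $M_i=W_i\cup_\Sigma E$, where $W_i$ is compact by completeness, and all the $M_i$ share a two-sided collar of $\Sigma$. Choose a compact connected manifold $E'$ with boundary $\Sigma$, for instance the connected sum of the components of $W_0$. Give it a metric that agrees with that of $E$ near $\Sigma$. The manifolds $\widehat M_i=W_i\cup_\Sigma E'$ are closed and connected. Let $Z_i(t)$ be the heat trace of $\widehat M_i$.

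\begin{proposition}\label{prop:closed}
Under \eqref{weak}, there are numbers $a_k$ and $C_N$, independent of $i$, such that
\begin{equation}\label{asym}
\Big|(4\pi t)^{n/2}Z_i(t)-\sum_{k<N}a_kt^k\Big|\le C_Nt^N,\qquad 0<t\le1.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:local} to $(M_i,\widehat M_i)$ with $S=W_i$, to $(M_i,M_0)$ with $S=E$, and to $(\widehat M_i,\widehat M_0)$ with $S=E'$. In each case $d\chi$ is supported in the common collar. This shows that $\theta_i-(Z_i-Z_0)=O(t^N)$ uniformly in $i$. The claim now follows from the expansion of $Z_0$.
\end{proof}

We call a family of closed manifolds satisfying \eqref{asym} \textbf{asymptotically isospectral}. Recall that $a_0$ is the volume, that $a_1=\frac16\int\scal$, and that
\begin{equation}\label{a2}
360\,a_2=\int\big(5\scal^2-2|\Ric|^2+2|\Rm|^2\big)\ \ge\ \int|\Rm|^2\qquad\text{if }n\le4.
\end{equation}

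\section{A lower bound for the heat kernel}

In this section $M$ is closed, $L=-\Delta$, and repeated indices are summed. Let $X_1,\dots,X_n$ be the standard horizontal vector fields on the orthonormal frame bundle. Let $du$ be the invariant measure on that bundle which projects to the Riemannian volume. Let $B$ be Brownian motion in $\bbR^n$ with generator $\sum\pa_i^2$, so that $d\langle B^i,B^j\rangle_r=2\delta_{ij}dr$ and $B_r$ has density $G_r(\xi)=(4\pi r)^{-n/2}e^{-|\xi|^2/4r}$. Solve
\[
dU_r=X_i(U_r)\circ dB^i_r,\qquad U_0=u.
\]
The projection $x_r$ of $U_r$ to $M$ is the diffusion generated by $L$. We write $\bbE_u$ for the expectation and $\bbE=\int\bbE_u\,du$. The $X_i$ are divergence free, so the theory of stochastic flows \cite[Ch.~4]{Kun} gives two facts.
\begin{enumerate}
\item[(S)] For almost every path $B$, the map $u\mapsto U_r$ preserves $du$.
\item[(R)] Under $\bbE$, the process $(U_{s-r},B_{s-r}-B_s)_{r\le s}$ has the same law as $(U_r,B_r)_{r\le s}$.
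\end{enumerate}

Let $R_{ji}(u)$ be the matrix of $R(ue_j,ue_i)$ in the frame $u$, where $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. For $0<s\le1$ put $w_s=G_{2-s}/G_2(0)$ and $h(r)=1-r/s$, and define
\[
S_i(r)=\int_0^rh\,R_{ji}(U)B\circ dB^j,\qquad
\eta_i=-\frac12\int_0^sh\,\Ric_{ij}(U)\,dB^j+S_i(s)\cdot\nabla\log w_s(B_s).
\]
Inside an expectation, $w$ and $\nabla w$ stand for $w_s(B_s)$ and $\nabla w_s(B_s)$. Note that $\bbE_uw=1$. The next lemma is a weighted form of the integration by parts formula of Bismut and Driver \cite{Bis,Dri}.

\begin{lemma}\label{lem:ibp}
Let $Y(x,y)\in T_xM$ be smooth. Evaluating $Y$ at $(x_0,x_s)$ and reading it in the frame $U_0$, we have
\[
\bbE[w\,\dv_xY]=-\bbE\Big[Y\cdot\Big(w\frac{B_s}{2s}+w\eta-\nabla w\Big)\Big].
\]
\end{lemma}

\begin{proof}
By linearity and density we may take $Y(x,y)=Y(x)f(y)$. Put
\[
\Phi(r,u,\xi)=\bbE_u[f(x_{s-r})\,w_s(\xi+B_{s-r})],\qquad D_j=X_j+\pa/\pa\xi_j,
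\]
so that $(\pa_r+D_jD_j)\Phi=0$. Write $\pa\Phi$ for the gradient in $\xi$. Since $w_s$ is radial, $\Phi$ is invariant under $(u,\xi)\mapsto(uA,A^{-1}\xi)$ for $A\in O(n)$. The Ricci identities therefore read
\[
[D_j,D_i]\Phi=-R_{ji}\xi\cdot\pa\Phi,\qquad[D_j,D_i]D_j\Phi=-R_{ji}\xi\cdot D_j\pa\Phi+\Ric_{ij}D_j\Phi.
\]
It follows that
\begin{equation}\label{drift}
(\pa_r+D_jD_j)D_i\Phi=\Ric_{ij}D_j\Phi-D_j(R_{ji}\xi)\cdot\pa\Phi-2R_{ji}\xi\cdot D_j\pa\Phi.
\end{equation}
Along $(r,U_r,B_r)$ we have $d\Phi=D_j\Phi\,dB^j$ and $d\,\pa\Phi=D_j\pa\Phi\,dB^j$, while $dS_i=hR_{ji}B\,dB^j+hD_j(R_{ji}\xi)\,dr$. By \eqref{drift} and It\^o's formula, the drifts cancel in
\[
h\,D_i\Phi+S_i\cdot\pa\Phi+\Phi\Big(\frac{B^i_r}{2s}-\frac12\int_0^rh\Ric_{ij}dB^j\Big),
\]
which is thus a martingale. Comparing $r=0$ with $r=s$ gives
\[
D_i\Phi(0,u,0)=\bbE_u\Big[f(x_s)\,w\Big(\frac{B^i_s}{2s}+\eta_i\Big)\Big].
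\]
Subtracting $\pa_i\Phi(0,u,0)=\bbE_u[f(x_s)\pa_iw]$ yields a formula for $X_i\Phi(0,u,0)$. Multiply it by $Y^i(u)$ and integrate by parts in $u$.
\end{proof}

\begin{lemma}\label{lem:eta}
There are $C$ and $c(s)$ depending only on $n$, with $|c(s)|\le Cs$, such that
\[
\bbE[w|\eta|^2]\le Cs\int_M|\Rm|^2,\qquad\bbE[w\,B_s\cdot\eta]=c(s)\int_M\scal.
\]
\end{lemma}

\begin{proof}
The functions $w_s$ and $(1+|\xi|^2)w_s|\nabla\log w_s|^2$ are bounded uniformly in $s\le1$. By (S), for any $\varphi\ge0$ we have
\[
\bbE\big[|\Rm(U_r)|^2\varphi(B_r)\big]=\bbE_u[\varphi(B_r)]\int_M|\Rm|^2 .
\]
The It\^o isometry thus bounds the Ricci term of $\eta$.

To avoid derivatives of the curvature, we follow Lyons and Zheng \cite{LZ} and write $S_i(s)$ as the mean of the forward and backward It\^o integrals. The forward one is bounded as before. In the backward one, write $B_r=(B_r-B_s)+B_s$ and take the factor $B_s$ outside the integral. By (R), the two resulting integrals are forward It\^o integrals for the reversed process, so they too have second moment at most $Cs\int|\Rm|^2$. This proves the first claim.

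For the second, integrate $\eta$ over $u$ first, using the stochastic Fubini theorem. By (S), this replaces $R_{ji}(U_r)$ by the constant tensor $\int R_{ji}(u)\,du$. That tensor is $O(n)$-invariant, so it equals $\int\scal$ times a universal tensor. This defines $c(s)$. The bound on $c(s)$ follows from the first claim on the round sphere and the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Let $v_s=\log H_s$ and
\[
I(s)=\bbE\big[w\,\big(v_s(x_0,x_s)-\log G_s(B_s)\big)\big].
\]
The small time expansion of $H_s$ and its Gaussian bounds give
\[
\bbE[v_s]=-\tfrac n2\log(4\pi es)\Vol M+o(1),\qquad\bbE[v_s^2]=O(\log^2s)
\]
as $s\to0$, and the same holds for $\log G_s(B_s)$. Since $w=1+O(s)$ in $L^2$, we get $I(0^+)=0$.

We have $(\pa_s+\sum\pa_i^2)w_s=0$ and $\pa_sv=L_yv+|\nabla_yv|^2$. It\^o's formula therefore gives
\[
\frac d{ds}\bbE[wv_s]=\bbE\big[w(2L_yv+|\nabla_yv|^2)+2\nabla w\cdot U_s^{-1}\nabla_yv\big].
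\]
Now reverse time by (R), noting that $v$ is symmetric, $w_s$ is even and $\nabla w_s$ is odd. With $Y=\nabla_xv$, Lemma~\ref{lem:ibp} gives
\begin{align*}
\frac d{ds}\bbE[wv_s]&=\bbE\big[w(2\dv_xY+|Y|^2)-2\nabla w\cdot Y\big]\\
&=\bbE\Big[w\Big(|Y|^2-2Y\cdot\Big(\frac{B_s}{2s}+\eta\Big)\Big)\Big]\ \ge\ -\bbE\Big[w\Big|\frac{B_s}{2s}+\eta\Big|^2\Big].
\end{align*}
A Gaussian computation shows that $\frac d{ds}\bbE[w\log G_s(B_s)]=-\bbE[w|B_s/2s|^2]$. Hence $I'(s)\ge-s^{-1}\bbE[wB_s\cdot\eta]-\bbE[w|\eta|^2]$, and by Lemma~\ref{lem:eta},
\[
I(1)\ge2\alpha_n\int_M\scal-C\int_M|\Rm|^2
\]
for some dimensional constant $\alpha_n$.

At $s=1$ we have $w=G_1(B_1)/G_2(0)$. Jensen's inequality for the probability measure $w\,d\mathbb P_u$ gives
\[
\log H_2(x_0,x_0)=\log\bbE_u[H_1(x_0,x_1)]\ge\bbE_u\big[w\log(H_1(x_0,x_1)/w)\big].
\]
Integrating over $u$, we find $\int_M\log(H_2(x,x)/G_2(0))\,dx\ge I(1)$. After rescaling the metric, this is the theorem with $\alpha_n$ in place of $\frac16$.

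Finally, as $t\to0$ the left side of the theorem is $\frac t6\int\scal+O(t^2)$. So $(\frac16-\alpha_n)\int\scal\ge0$ on every closed $n$-manifold. Products of surfaces with tori realize both signs of $\int\scal$, hence $\alpha_n=\frac16$.
\end{proof}

\section{Volume of balls in dimension four}

\begin{proposition}\label{prop:volume}
For an asymptotically isospectral family of closed four-manifolds, there is $\kappa>0$ such that $\Vol B(x,r)\ge\kappa r^4$ for all $x$ and all $r\le1$.
\end{proposition}

\begin{proof}
Put $A=(4\pi t)^2H_t(x,x)$. By \eqref{asym}, \eqref{a2} and Theorem~\ref{thm:log},
\[
\int_M(A-1-\log A)\le Ct^2,\qquad 0<t\le1.
\]
The integrand is nonnegative and at least $A/2-1$. So there is $C_1$ such that every measurable set $S$ satisfies
\begin{equation}\label{weyl}
\int_SH_t(x,x)\,dx\le t^{-2}\Vol S+C_1,\qquad0<t\le1.
\end{equation}

Fix an integer $m>e(C_1+1)$, and let $\kappa<\min(a_0,(4m)^{-12})$. Suppose that some ball of radius $r\le1$ has $\Vol B(x,r)\le\kappa r^4$. On the manifold in question, choose one with $r>0$ minimal. As $B(x,r)\ne M$, there is a minimizing geodesic of length $r$ from $x$. Along it we find $m$ disjoint balls $B(y_j,r/2m)\subset B(x,r)$.

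The functions $f_j=(r/2m-d(y_j,\cdot))_+$ satisfy $\|df_j\|_2^2\le\kappa r^4$, and $\|f_j\|_2^2\ge\kappa(r/4m)^6$ by the minimality of $r$. Take $t=r^2(4m)^{-6}$. By the spectral theorem and Jensen's inequality, $\langle e^{-t\Delta}f_j,f_j\rangle\ge e^{-1}\|f_j\|_2^2$. The $f_j$ are orthogonal, so \eqref{weyl} with $S=B(x,r)$ gives
\[
m/e\le(4m)^{12}\kappa+C_1<1+C_1,
\]
a contradiction.
\end{proof}

\section{Smoothing by local Ricci flow}

In this section the dimension is four, and a subscript $t$ refers to a smooth, possibly incomplete, Ricci flow $g(t)$. Besides Shi's interior derivative estimates \cite{Shi}, we use the following facts. Their constants are universal.
\begin{enumerate}
\item[(F1)] \cite[Cor.~3.3]{ST2} If $|\Rm|\le1/t$ and $B_0(x,r)$ is relatively compact, then the balls $B_t(x,r-C_0\sqrt t)$ decrease with $t$. In particular $\pa_td_t(x,\cdot)\ge-C_0t^{-1/2}$ on them.
\item[(F2)] \cite[Prop.~4.2]{LT} If $(N,h)$ satisfies $|\Rm|\le r^{-2}$, there is a Ricci flow on $N\times[0,cr^2]$ with $|\Rm|\le Cr^{-2}$ whose initial metric equals $h$ on $\{x:B_h(x,r)\Subset N\}$.
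\item[(F3)] \cite[Thm.~3.1]{Chen} If $B_t(x,r)$ is relatively compact and $|\Rm|\le1/t$ on it for all $t$, and if $|\Rm|\le r^{-2}$ on $B_0(x,r)$ at $t=0$, then $|\Rm|\le Cr^{-2}$ on $B_t(x,r/2)$.
\end{enumerate}

\begin{lemma}\label{lem:flow}
There is a universal $\alpha\in(0,1)$ such that the following holds whenever $\kappa\in(0,1]$ and $\eta>0$ is small enough in terms of $\kappa$. Let $g(t)$, $0\le t\le T\le\eta^2$, be a Ricci flow with $|\Rm|\le\alpha/t$ and $B_0(x,2)$ relatively compact. Assume that
\[
\int_{B_0(x,2)}|\Rm_{g(0)}|^2\le e^{-1/\eta},\qquad\Vol_0B_0(y,r)\ge\kappa r^4\quad(y\in B_0(x,1),\ r\le1).
\]
Then for $0<t\le T$ and $\sqrt t\le r\le10^{-2}$,
\begin{equation}\label{concl}
t|\Rm|(x,t)\le\eta^{100},\qquad B_0(x,r)\subset B_t(x,2r),\qquad\Vol_tB_0(x,r)\ge\kappa r^4/2.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a weak $L^2$ bound.} Let $f=|\Rm|$, so that $\pa_tf\le-\Delta f+Cf^2$. We claim that for all $t\le T$ and $\lambda>0$,
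\begin{equation}\label{weakL2}
\lambda^2\Vol_t\big(B_t(x,\tfrac12)\cap\{f>\lambda\}\big)\le Q:=Ce^{-1/\eta}.
\end{equation}
Put $z=1-d_t(x,\cdot)-t^{1/8}$. Let $\chi=\exp(-z^{-3})$ where $z>0$, and $\chi=0$ elsewhere. For $u=(f-\lambda)_+$, an integration by parts gives
\begin{equation}\label{evol}
\frac d{dt}\int\chi u^{3/2}\le\int\Big(\pa_t\chi+\frac{|\nabla\chi|^2}\chi\Big)u^{3/2}+C\int\chi f^{5/2}.
\end{equation}
By (F1), $\pa_tz\le-\frac1{16}t^{-7/8}$ when $\eta$ is small. So the bracket is at most $\chi z^{-4}(9z^{-4}-\frac3{16}t^{-7/8})$. This is negative unless $z^{-3}\ge ct^{-21/32}$, and in that case it is at most $C\exp(-c't^{-21/32})$. On the other hand $u\le1/t$, and $\Vol_tB_t(x,1)\le Ce^{C/\sqrt t}$ by volume comparison. Since $\frac{21}{32}>\frac12$, the first integral on the right of \eqref{evol} is at most $e^{-2/\sqrt t}$.

Let $A=\sup_{t,\lambda}\lambda^2\int_{\{f>\lambda\}}\chi$, which is finite. Since $f\le\alpha/t$, the layer cake formula gives $\int\chi f^{5/2}\le5A(\alpha/t)^{1/2}$. Also $u=0$ for $t\ge\alpha/\lambda$, so we need only integrate \eqref{evol} up to time $s=\min(T,\alpha/\lambda)$. We get
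\[
\int\chi u^{3/2}\le\lambda^{-1/2}e^{-1/\eta}+e^{-2/\sqrt s}+CA(\alpha s)^{1/2}.
\]
Multiply by $\lambda^{1/2}\le(\alpha/s)^{1/2}$, and use that $u\ge\lambda$ where $f>2\lambda$. This gives $A/4\le2e^{-1/\eta}+C\alpha A$. We fix $\alpha$ so small that the last term can be absorbed. As $\chi\ge e^{-64}$ on $B_t(x,\frac12)$, this proves \eqref{weakL2}.

\emph{Step 2: consequences of a volume bound.} Call $(y,s)$ \emph{$v$-thick} if $\Vol_sB_s(y,\sqrt s)\ge vs^2$. Let $\sqrt t\le r\le10^{-2}$. Suppose that for every $s\in(0,t]$, the ball $B_s(y,2r)$ lies in $B_s(x,\frac14)$ and consists of $v$-thick points. We show that \eqref{concl} holds with $y$ in place of $x$, if $\eta$ is small in terms of $v$ and $\kappa$.

By Shi's estimate, $|\nabla\Rm|\le Cs^{-3/2}$. So if $sf\ge\beta$ at a point of $B_s(y,2r)$, then $sf>\beta/2$ on the ball of radius $c\beta\sqrt s$ about it. That ball has volume at least $cv\beta^4s^2$. By \eqref{weakL2}, a $2\sqrt s$-separated set of such points has at most $C_vQ\beta^{-6}$ elements. In particular $sf\le C_vQ^{1/6}\le\eta^{100}$ on $B_s(y,2r)$. Moreover, along any minimizing $g(s)$-geodesic $\gamma$ from $y$ of length less than $2r$,
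\[
\int_\gamma sf\le\int_0^\infty\min\big(2r,\,C_vQ\beta^{-6}\sqrt s\big)\,d\beta\le C_vQ^{1/6}r^{5/6}s^{1/12}.
\]
Thus $|\pa_sd_s(y,y')|\le C_vQ^{1/6}r^{5/6}s^{-11/12}$ as long as $d_s(y,y')<2r$. The integral of this bound over $[0,t]$ is less than $r$. Hence $S=B_0(y,r)$ lies in $B_s(y,2r)$ for all $s\le t$.

Finally, \eqref{weakL2} gives $\int_Sf\le2(Q\Vol_sS)^{1/2}$, so that $\pa_s(\Vol_sS)^{1/2}\ge-CQ^{1/2}$. Since $t\le r^2$, we get $\Vol_tS\ge\kappa r^4/2$.

\emph{Step 3: induction on time.} By volume comparison, \eqref{concl} at $y$ with $r=\sqrt t$ implies that $(y,t)$ is $v_0$-thick, where $v_0=c\kappa$ and $c\le1$ is universal. Call $(y,t)$ \emph{admissible} if $d_t(x,y)\le\frac14-K\sqrt t$, where $K$ is a large universal constant. We claim that all admissible points are $v_0$-thick.

This is true for small $t$, since the flow is smooth. Assume it up to time $t/2$, and let $(y,t)$ be admissible. By (F1), for $s\le t$ each point of $B_s(y,2\sqrt t)$ lies in $B_s(x,\frac14)$ and is admissible at time $\min(s,t/2)$. The metrics $g(s)$ with $t/2\le s\le t$ are uniformly equivalent, so each such point is $c'v_0$-thick at time $s$. Step 2 with $r=\sqrt t$ shows that $(y,t)$ is $v_0$-thick, and the claim follows. Now apply Step 2 with $y=x$.
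\end{proof}

We assemble these local flows using the scheme of Hochard and Simon--Topping \cite{ST1}.

\begin{proposition}\label{prop:smooth}
Given $\kappa\in(0,1]$ and $\delta>0$, there is $\eps>0$ with the following property. Let $(M,g)$ be a closed four-manifold with $\Vol B(x,r)\ge\kappa r^4$ for $r\le1$. Let $P\subset M$ be a nonempty finite set such that $\rho=\dist(\cdot,P)$ satisfies $\rho\le1$ and
\begin{equation}\label{small}
\int_{B(x,\rho(x)/2)}|\Rm|^2\le\eps\qquad\text{for all }x.
\end{equation}
Then $M$ has a smooth metric $\tilde g$ for which $\tilde\rho=\dist_{\tilde g}(\cdot,P)$ satisfies
\[
c\rho\le\tilde\rho\le3\rho,\qquad|\Rm_{\tilde g}|\le\delta\tilde\rho^{-2},\qquad\Vol_{\tilde g}B_{\tilde g}(x,\tilde\rho(x)/2)\ge c\kappa\tilde\rho(x)^4,
\]
where $c$ is universal. If moreover $|\Rm_g|\le\rho(x)^{-2}$ on $B(x,\rho(x)/2)$, then near $x$ we have $C^{-1}g\le\tilde g\le Cg$ and $|\nabla^g\tilde g|\le C/\rho$, with $C=C(\kappa,\delta)$.
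\end{proposition}

\begin{proof}
Let $\eta$ be small, and put $\eps=e^{-1/\eta}$, $r_k=2^k$ and $t_k=\eta^2r_k^2$. We construct compatible Ricci flows on $\{\rho>10r_k\}\times[0,t_k]$, starting from $g$, with $|\Rm|\le\alpha/t$. To begin, choose $k_0$ so negative that the flow of $g$ exists on $M\times[0,t_{k_0}]$ with $|\Rm|\le\eta^{100}r_{k_0}^{-2}$.

Suppose stage $k$ is constructed. Lemma~\ref{lem:flow}, rescaled by $r_k$, applies at every point of $N=\{\rho>13r_k\}$. It gives $t|\Rm|\le\eta^{100}$ on $N$. Apply (F2) to $(N,g(t_k))$ with $r=K\sqrt{t_k}$, where $K$ is a large universal constant. This produces a flow for a further time $3t_k$ with $|\Rm|\le\alpha/4t_k$. By (F1), its initial metric is $g(t_k)$ on $\{\rho>20r_k\}$. This completes stage $k+1$. We stop when the domain is empty.

On $\{\rho>14r_k\}$, measure norms with respect to $t_k^{-1}g(t_k)$. This metric has curvature $O(\eta^{100})$. By \eqref{concl} and \cite{CGT}, its injectivity radius is bounded below in terms of $\kappa$. By Shi's estimates and interpolation, it differs from $t_k^{-1}g(t_{k-1})$ by $O(\eta^{10})$ in $\mathcal C^2$. By (F1), its unit balls have $g$-diameter $O(\eta r_k)$. A partition of unity therefore gives cutoffs $\chi_k$, bounded in $\mathcal C^2$, which vanish where $\rho\le15r_k$ and equal one where $\rho\ge19r_k$. Set
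\[
\tilde g=g(t_{k_0})+\sum_{k>k_0}\chi_k\big(g(t_k)-g(t_{k-1})\big).
\]

Suppose $15r_k\le\rho(x)\le30r_k$ with $k>k_0$. On $B_0(x,r_k/100)$, the metric $t_k^{-1}\tilde g$ is $O(\eta^{10})$-close to $t_k^{-1}g(t_k)$ in $\mathcal C^2$. Hence $|\Rm_{\tilde g}|\le C\eta^8r_k^{-2}$ there. With $r=r_k/1000$, \eqref{concl} and (F1) give
\[
B_0(x,r)\subset B_{\tilde g}(x,3r)\subset B_{\tilde g}(x,6r)\subset B_0(x,8r),\qquad\Vol_{\tilde g}B_0(x,r)\ge\kappa r^4/4.
\]
In particular $\tilde\rho(x)\ge6r$. Where $\rho\le60r_{k_0}$, the metric $\tilde g$ is $\mathcal C^0$-close to $g$ and has curvature $O(\eta^8r_{k_0}^{-2})$. Following a minimizing $g$-geodesic to $P$ in steps of length $r$, we get $\tilde\rho\le3\rho$. The three estimates follow once $\eta$ is small.

Under the additional hypothesis, (F3) and Shi's estimate give $|\Rm|\le C\rho^{-2}$ and $|\nabla\Rm|\le C\rho^{-2}t^{-1/2}$ near $x$. Integrating in $t$ proves the last assertion.
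\end{proof}

\section{Manifolds with almost flat annuli}

It is essential that $\delta$ in the next statement does not depend on $m$. The last sentence of the statement is needed only when $\cU_\infty\neq\emptyset$.

\begin{proposition}\label{prop:necks}
Given $\kappa>0$, there is $\delta>0$ with the following property. For each $m$, there are finitely many diffeomorphism types of closed four-manifolds containing a nonempty set $P$ of at most $m$ points such that $\rho=\dist(\cdot,P)$ satisfies
\[
|\Rm|\le\delta\rho^{-2},\qquad\Vol B(x,\rho(x)/2)\ge\kappa\rho(x)^4\qquad\text{on }M\setminus P.
\]
The same holds for manifolds marked by a co-oriented embedding of a fixed closed three-manifold $\Sigma$, provided that $\rho$ is uniformly bounded above, and that on a collar $\Sigma\times[-1,1]$ the metric and its inverse are uniformly bounded in $\mathcal C^1$ and $\rho$ is uniformly bounded below.
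\end{proposition}

\begin{proof}
Constants $c$ and $C$ depend only on $\kappa$. On $M\setminus P$ put $\hat g=\rho^{-2}g$ and $\tau=\log\rho$, and let $\nu$ be the volume measure of $\hat g$. By \cite{CGT}, $\inj_g(x)\ge c\rho(x)$. So the $\hat g$-balls $\widehat B$ of any given radius have $\nu$-measure bounded above and below.

\emph{Step 1: a defect measure.} Let $L=-\Delta$. Riccati comparison along minimizing geodesics from $P$ gives $L\rho\le3(1+\delta)/\rho$ in the sense of distributions. So
\[
\mu=\rho^{-3}\big(3(1+\delta)\rho^{-1}-L\rho\big)\,d\!\Vol
\]
is a nonnegative measure on $M\setminus P$. Let $\psi$ be Lipschitz, compactly supported in $M\setminus P$, and locally a function of $\tau$. Integration by parts gives
\begin{equation}\label{flux}
\int\psi\,d\mu=3\delta\int\psi\,d\nu+\int\pa_\tau\psi\,d\nu.
\end{equation}

\emph{Step 2: conical points.} Call $x$ \emph{$\theta$-conical} if there are a closed three-manifold $Y$ of constant curvature one and an embedding $\Phi:[e^{-3},e^3]_r\times Y\to M\setminus P$, with $x\in\Phi(\{1\}\times Y)$, such that
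\[
\|\rho(x)^{-2}\Phi^*g-(dr^2+r^2g_Y)\|_{\mathcal C^1}<\theta,\qquad|\rho\circ\Phi/\rho(x)-r|<\theta.
\]
This is an open condition on $x$. We claim that for each $\theta$ there is $c_\theta>0$ such that
\begin{equation}\label{rigid}
\delta\le c_\theta\ \text{ and }\ \mu(\widehat B(x,20))\le c_\theta\quad\Longrightarrow\quad x\text{ is $\theta$-conical}.
\end{equation}

If not, take a sequence of counterexamples with $c_\theta\to0$, scaled so that $\rho(x)=1$. A subsequence of the balls converges in $\mathcal C^{1,1/2}$ to a flat manifold \cite{Pet}. The functions $\rho$ are uniformly semiconcave, so their limit satisfies $|\nabla\rho|=1$ almost everywhere, and also $L\rho=3/\rho$. Thus $f=\rho^2/2$ is smooth, with $Lf=4$ and $|\nabla f|^2=2f$. Bochner's formula gives $|\nabla^2f|^2=4$, which forces $\nabla^2f=g$. The level set $\{\rho=1\}$ therefore has constant curvature one. By Myers' argument, its component $Y$ through $x$ is compact, of diameter at most $\pi$. The flow of $\nabla\rho$ then embeds the cone $[e^{-4},e^4]\times Y$ isometrically. So $x$ is $\theta$-conical far along the sequence, a contradiction.

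\emph{Step 3: tubes.} Fix a small $\theta$, and let $x$ be $\theta$-conical. In the region $e^{-2}\le r\le e^2$, every minimizing geodesic to $P$ starts in a direction close to $-\pa_r$, since $\rho$ decreases along it at unit rate. So $\rho$ increases along $\pa_r$, and the level sets of $\rho$ there are graphs over $Y$.

Call a component of a level set of $\rho$ a \emph{$\theta$-section} if it contains a $\theta$-conical point. The union of the $\theta$-sections is open, and we call its components \emph{tubes}. A tube has exactly one section at each level $\tau$ in some interval $(a,b)$. Patching the fields $\pa_r$ gives a smooth vector field along which $\rho$ increases, so the tube is diffeomorphic to $Y\times(a,b)$. We have $a=-\infty$ for exactly $|P|$ tubes, and these are punctured balls about the points of $P$.

Let $\mathcal B$ be the complement in $M\setminus P$ of all tubes. Let $W$ be the cardinality of a maximal subset of $\mathcal B$ that is $1$-separated for $\hat g$. Call a tube \emph{long} if $b-a>200$, and call $\{a+50<\tau<b-50\}$ its \emph{core}. Let $K$ be the complement of the cores in $M\setminus P$. Sections have bounded $\hat g$-diameter, and the finite ends of tubes lie in $\mathcal B$. So $K$ contains the $20$-neighborhood of $\mathcal B$ and lies within bounded distance of $\mathcal B$. Hence $K$ is covered by $CW$ unit balls, and there are at most $CW$ long tubes.

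\emph{Step 4: $W\le C'm$, with $C'$ depending only on $\kappa$.} For a long tube $T$, let $F_T(s)=\nu(T\cap\{s<\tau<s+1\})$. We first show that, given $\gamma>0$, for $\delta$ small enough
\begin{equation}\label{creep}
F_T(b-51)-F_T(a+50)\le\gamma\qquad\text{whenever }a>-\infty.
\end{equation}
Choose $\theta'<\theta$ so that $|F_T(s)-\Vol Y|\le\gamma/4$ whenever the section at level $s$ is a $\theta'$-section. Note that $\Vol Y=2\pi^2/|\pi_1Y|$ is constant along $T$. Applying \eqref{flux} to a trapezoidal function on $T$ gives, for $a+50\le s_1<s_2\le b-51$,
\[
F_T(s_2)-F_T(s_1)\le C\delta(s_2-s_1)-\mu\big(T\cap\{s_1+1<\tau<s_2\}\big).
\]
If there is no $\theta'$-section with level in $(s_1,s_2)$, then by \eqref{rigid} the last measure is at least $c_{\theta'}\lfloor(s_2-s_1-1)/50\rfloor$. For small $\delta$, the right side is then at most $\gamma/4$, however large $s_2-s_1$ is. Apply this below the first $\theta'$-section in $[a+50,b-51]$ and above the last one, or to the whole interval if there is none. This proves \eqref{creep}.

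Now let $\psi=1$ on $K$, and let $\psi$ decrease to zero, linearly in $\tau$, over the first unit interval at each finite end of each core. By \eqref{rigid}, and since the balls $\widehat B(x,20)$ about our $W$ points have bounded overlap, $\int\psi\,d\mu\ge c\,c_\theta W$. Each of the $|P|$ tubes with $a=-\infty$ contributes at most $C$ to the last term of \eqref{flux}. The other tubes are controlled by \eqref{creep}. Thus
\[
c\,c_\theta W\le C\delta W+C\gamma W+Cm.
\]
Choosing first $\gamma$ and then $\delta$ small gives $W\le C'm$.

\emph{Step 5: finiteness.} Move the boundary of $K$ by a bounded distance, so that it consists of smooth hypersurfaces $\Phi(\{1\}\times Y)$. By Step 4, $K$ has boundedly many components, and on each of them $\rho$ varies by a bounded factor. Rescale each component so that $\max\rho=1$ on it. It then has bounded diameter, and a neighborhood of definite size with bounded curvature and injectivity radius bounded below.

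In any sequence of such manifolds, these neighborhoods subconverge in $\mathcal C^{1,1/2}$ \cite{Pet}. The embeddings $\Phi$ at the boundary are bounded in $\mathcal C^2$, so they subconverge in $\mathcal C^1$. Hence $K$ has finitely many possible diffeomorphism types. The manifold $M$ is obtained from $K$ by attaching balls and cylinders $Y\times[0,1]$ along the boundary. Spherical three-manifolds have finite mapping class groups \cite{McC}, so there are finitely many possible results.

In the marked case, shorten the cores so that $K$ contains the collar. This adds a bounded number of unit balls. The embeddings of $\Sigma$ also subconverge in $\mathcal C^1$, so along a subsequence they are isotopic and can be matched by the diffeomorphisms of $K$.
\end{proof}

\section{Curvature bounds from the heat invariants}

We return to arbitrary dimension. The following estimate is a form of the bootstrap of \cite{BPP} that needs no Sobolev constant.

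\begin{lemma}\label{lem:gilkey}
On every closed $n$-manifold, for $k\ge3$ and $0\le j\le k-2$,
\[
\int|\nabla^j\Rm|^{2k/(j+2)}\le C(n,k)\,E_k,\qquad\text{where }E_k=|a_k|+\int|\Rm|^k.
\]
\end{lemma}

\begin{proof}
Put $m=k-2$. Call a \emph{remainder} a universal sum of integrals of contractions of $\nabla^{j_1}\Rm\otimes\dots\otimes\nabla^{j_l}\Rm$ with $l\ge3$ and $\sum(j_i+2)=2k$. Then $\sum j_i\le2m-2$, and after integrating by parts we may assume that all $j_i<m$. By \cite{BGO},
\[
(-1)^ka_k=\int\big(c_k|\nabla^m\scal|^2+c_k'|\nabla^m\Ric|^2\big)+\text{remainder},\qquad c_k,c_k'>0.
\]
By the Bianchi identities, $\int|\nabla^m\Rm|^2$ equals $\int(4|\nabla^m\Ric|^2-|\nabla^m\scal|^2)$ up to a remainder.

Let $N_j$ be the $L^{2k/(j+2)}$ norm of $\nabla^j\Rm$. Hamilton's interpolation inequality \cite[Thm.~12.1]{Ham} gives $N_j^2\le CN_{j-1}N_{j+1}$, with $C$ independent of the metric. Hence $N_j\le CN_0^{1-j/m}N_m^{j/m}$. By the inequalities of H\"older and Young, a remainder is at most $\eps N_m^2+C_\eps N_0^k$. Thus $N_m^2\le CE_k$, and the other cases follow by interpolation.
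\end{proof}

Suppose that $|\Rm|\le1$ and $\inj\ge c$. Sobolev embedding on small balls and Lemma~\ref{lem:gilkey} then give
\begin{equation}\label{sup}
\|\nabla^j\Rm\|_\infty\le C\sum_{i=j}^{j+n}E_k^{(i+2)/2k},\qquad k\ge j+n+2.
\end{equation}

The next proof shares its outline with \cite{LWZ}: the heat invariants force a degenerating sequence to contain a closed geodesic much shorter than the curvature scale. There the geodesic is detected by the wave trace. We detect it by the heat trace, as in the case of bounded curvature \cite{Zhou}.

\begin{proposition}\label{prop:bounds}
Consider an asymptotically isospectral family of closed $n$-manifolds on which $\int|\Rm|^p$ is bounded for some $p>n/2$. Then the injectivity radius is uniformly bounded below, and each $\nabla^j\Rm$ is uniformly bounded.
\end{proposition}

\begin{proof}
Let $\ell=\min(1,\inj,\|\Rm\|_\infty^{-1/2})$ and $h=\ell^{-2}g$. For $k\ge p$,
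\[
E_k(h)\le C_k\big(\ell^{2k-n}+\|\Rm_h\|_\infty^{k-p}\,\ell^{2p-n}\big).
\]
Using \eqref{sup} with $j=0$ and one fixed $k$, we get $\|\Rm_h\|_\infty\le C\ell^{4\beta}$ for some $\beta\in(0,\frac12)$. Hence $E_k(h)\le C_k\ell^{2\beta k}$ for all large $k$, and \eqref{sup} gives
\begin{equation}\label{gain}
\|\nabla^j\Rm_h\|_\infty\le C_j\ell^{\beta(j+2)}\qquad\text{for all }j.
\end{equation}
It remains to bound $\ell$ from below.

If $\ell$ is small, then $\inj(h)=1$ by \eqref{gain}. By Klingenberg's lemma, $h$ has a closed geodesic $\sigma$ of length $2$. Let $s=c\ell^{-\beta}$. For each $x$, pull $h$ back by $\exp_x$ to the ball of radius $s$ in $T_xM$. By \eqref{gain}, after scaling to the unit ball these metrics and their inverses are bounded in $\CI$. Let $\widetilde H$ be the Dirichlet heat kernel of the pulled back metric, and let $u_k(x)$ be the local heat coefficients of $h$. The Minakshisundaram--Pleijel parametrix gives, uniformly,
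\[
\widetilde H_1(0,0)=(4\pi)^{-n/2}\sum_{k<N}u_k(x)+O(s^{-2N}),\qquad\widetilde H_1(0,v)\ge c\quad\text{for }|v|\le3.
\]
Brownian motion on the ball projects to Brownian motion on $M$, so
\[
H^h_1(x,x)\ge\sum_{\exp_xv=x}\widetilde H_1(0,v).
\]

Suppose $d_h(x,\sigma)\le\frac12$, and lift to $T_xM$ the loop that goes from $x$ to $\sigma$, around $\sigma$, and back. If the lift were closed, then $\sigma$ would lift to a closed geodesic. This is impossible, because $|v|^2$ is strictly convex on the ball. So the sum contains a term with $0<|v|\le3$. The set of such $x$ has $h$-volume at least $c$. Integrating over $M$, whose $h$-volume is $a_0\ell^{-n}$, we find
\[
\Tr e^{-\ell^2\Delta_g}\ge(4\pi\ell^2)^{-n/2}\sum_{k<N}a_k\ell^{2k}-C_N\ell^{2\beta N-n}+c.
\]
Comparison with \eqref{asym} at $t=\ell^2$ gives $c\le C_N\ell^{2\beta N-n}$. Choosing $N>n/2\beta$ bounds $\ell$ from below.
\end{proof}

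\section{Compactness and finiteness of relatively isospectral families}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
By Proposition~\ref{prop:closed}, the manifolds $\widehat M_i$ are asymptotically isospectral. Proposition~\ref{prop:bounds} applies to them, using $p=2$ and \eqref{a2} when $n\le3$. Their volume is fixed, so their diameter is bounded. By the Cheeger--Gromov theorem, along a subsequence there are diffeomorphisms $\phi_k:\widehat M\to\widehat M_{i_k}$ under which the metrics converge in $\CI$.

Let $\iota_k$ be the isometric embedding into $\widehat M_{i_k}$ of a fixed open neighborhood of $E'$. The maps $\phi_k^{-1}\iota_k$ are isometries for convergent metrics, so a subsequence converges in $\CI$ on compact sets to a local isometry $\iota$. Being a limit of injective local diffeomorphisms, $\iota$ is injective. Hence there are diffeomorphisms $\psi_k\to\operatorname{Id}$ of $\widehat M$ with $\psi_k\iota=\phi_k^{-1}\iota_k$ near $E'$. After replacing $\phi_k$ by $\phi_k\psi_k$, we have $\phi_k\iota=\iota_k$ near $E'$. Now remove $\iota(E')$ from $\widehat M$, attach $E$ in its place, and extend each $\phi_k$ by the identity on $E$.
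\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We may assume $\kappa\le1$. Take $\delta$ from Proposition~\ref{prop:necks} for the constant $c\kappa$ of Proposition~\ref{prop:smooth}, and then take $\eps$ from Proposition~\ref{prop:smooth}. Fix $r_0\le1$.

Consider the balls of radius at most $r_0$ on which $\int|\Rm|^2\ge\eps$. Select them one at a time, each time taking one of least radius that is disjoint from those already selected. This stops after at most $\Lambda/\eps$ steps. Let $P$ consist of their centers together with an $r_0$-dense set, which can be chosen with at most $CV/\kappa r_0^4$ points. Then $\rho\le r_0$.

Any ball $B(x,r)$ under consideration meets a selected ball of radius at most $r$, so $\rho(x)<2r$. This proves \eqref{small}. Proposition~\ref{prop:smooth} now provides a metric to which Proposition~\ref{prop:necks} applies, with $m$ depending only on $\Lambda$, $V$, $\kappa$ and $r_0$.
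\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Part (i) follows from Propositions~\ref{prop:closed} and~\ref{prop:volume}, since small balls centered in $K_i$ are the same in $M_i$ and in $\widehat M_i$.

For (ii), the manifolds $\widehat M_i$ satisfy the hypotheses of Theorem~\ref{thm:finite}, by \eqref{a2} and Proposition~\ref{prop:volume}. This settles the case $\cU_\infty=\emptyset$. In general, the metric is fixed on a collar of $\Sigma$. So in the preceding proof we can take $r_0$ so small, independently of $i$, that within distance $2r_0$ of $\Sigma$ we have $|\Rm|\le r_0^{-2}$ and $\int_{B(x,r_0)}|\Rm|^2<\eps$. We can also choose the $r_0$-dense set at distance at least $r_0/4$ from $\Sigma$. By the last assertion of Proposition~\ref{prop:smooth}, the marked form of Proposition~\ref{prop:necks} then applies. So the $W_i$ have finitely many diffeomorphism types relative to their boundary $\Sigma$, and hence so do the $M_i=W_i\cup_\Sigma E$.

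For (iii), it suffices by Theorem~\ref{thm:compact} to bound $Q_i=\|\Rm\|_{L^\infty(\widehat M_i)}$. Suppose $Q_i\to\infty$ along a subsequence, and multiply the metric by $Q_i$. The maximum is then attained at a point $x_i\in W_i$. It lies in $K_i$ for large $i$, as the curvature of $\cU_\infty$ is bounded on $W_0\setminus K_0$. The rescaled metrics have $|\Rm|\le1$, and $\inj\ge c$ by Proposition~\ref{prop:volume} and \cite{CGT}. Since $\int|\Rm|^2$ is scale invariant, each $E_k$ is bounded, and \eqref{sup} bounds $|\nabla\Rm|$. Hence $\int_{B(x_i,Q_i^{-1/2})}|\Rm|^2\ge c$ for the original metrics, contrary to the hypothesis.
\end{proof}

\end{document}
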